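\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title{Effective bounds for threefolds fibered by K3 and abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound explicitly the discriminant of the lattice of invariant classes of a non-isotrivial fibration by K3 or abelian surfaces. Over a rational or elliptic curve the bounds are $5^{84}$ and $5^{20}$, whatever the singular fibers are. Over an arbitrary curve they are polynomial in the genus. We deduce that every Calabi--Yau threefold with a K3 fibration is birational to a hypersurface in $\PP^4$ of degree less than $10^{134}$. The proof rests on an inequality showing that a large discriminant forces the singular fibers to be few.
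\end{abstract}
\maketitle

\section*{Introduction}

Schoen's fiber products \cite{Schoen} and the Kummer fibrations attached to them by G.~Kapustka and M.~Kapustka \cite{KK} are Calabi--Yau threefolds fibered by abelian and by K3 surfaces. They are accessible because they come with models of small degree, such as double octics. For an arbitrary fibration no such model is given, and even the degree of the fibers is unknown. Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} proved that fibered Calabi--Yau threefolds are bounded, but their theorem supplies no number.

Our aim is to obtain explicit bounds. We show that a Calabi--Yau threefold with a K3 fibration is birational to a hypersurface of degree less than $10^{134}$ (Theorem \ref{cy}). The main step is a bound for the discriminant of the invariant lattice of the fibers (Theorem \ref{lattice}). It holds in any Kodaira dimension and needs no hypothesis on the singular fibers. Over $\PP^1$ it equals $5^{84}$ for K3 fibers and $5^{20}$ for abelian fibers. Over a curve of genus $g$ it is an explicit polynomial in $g$. The same bound holds for the invariant part of the Brauer group.

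These bounds are quantitative function field analogues of conjectures of Shafarevich and V\'arilly-Alvarado; see \cite{OSZ, CC} for the arithmetic questions. The closest geometric results are the following. Bakker and Tsimerman \cite{BT} bounded the primes modulo which two non-isogenous non-isotrivial elliptic surfaces can be congruent. Looper and Yap \cite{LY} bounded the torsion of abelian varieties over function fields, and their bound was made polynomial in the genus in \cite{GG, DA}. Theorem \ref{genus} is a counterpart in weight two of the latter result.

Section 1 deals with variations of Hodge structure. We sum Kudla's Green function \cite{Ku} over a lattice and over its dual. The resulting Kudla--Millson forms \cite{KM} cancel by Poisson summation; this is the symmetry behind the modularity of Noether--Lefschetz numbers \cite{MP}. What remains is a positive function, whose poles at the singular fibers can be estimated by the geometry of numbers. Automorphic forms with known divisors were applied to families of K3 surfaces in \cite{BKPS}. Our use of positivity in Poisson's formula is in the spirit of \cite{CE}. The plan of opposing local lower bounds to the Arakelov inequality, and the use of Fej\'er's kernel, go back to Hindry and Silverman \cite{HS}. Section 2 contains the applications to fibrations. We work over $\C$.

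\section{Variations of K3 type over a curve}

Let $C$ be a smooth projective connected curve of genus $g$, and $U\subset C$ a nonempty Zariski open set. A \emph{variation of K3 type} on $U$ consists of
\begin{itemize}
\item a local system $\TT$ of free abelian groups of rank $r$,
\item a flat $\Q$-valued symmetric form $(\,,)$ of signature $(2,r-2)$,
\item a holomorphic line subbundle of $\TT\otimes\OO_U$ whose local generators $\omega$ satisfy $(\omega,\omega)=0$ and $(\omega,\bar\omega)>0$.
\end{itemize}
We trivialize $\TT$ on the universal cover. Let $T$ be its fiber, $V=T\otimes\R$, and let $\Gamma$ be the monodromy group. The number to be bounded is
$$h(\TT)=\#(T\otimes\Q/\Z)^\Gamma .$$
It is finite exactly when $T^\Gamma=0$. We call $\TT$ \emph{transcendental} if the line $\C\omega$ is not constant and no nonzero vector of $T$ is identically orthogonal to $\omega$. In this case $r\ge3$.

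A variation extends across the points with trivial local monodromy. We may therefore assume that the local monodromy is nontrivial at every point of $S=C\setminus U$. With $dd^c=\frac{i}{2\pi}\partial\bar\partial$, we put
$$s=\#S,\qquad \Omega=-dd^c\log(\omega,\bar\omega),\qquad A=\int_U\Omega .$$
Thus $A$ is the (rational) degree of the Hodge bundle.

\begin{thm}\label{height}
Let $\TT$ be transcendental and let $x=h(\TT)^{1/r}$.
\begin{enumerate}
\item[(a)] If $x\ge625$, then $s\le 25A/\sqrt x$.
\item[(b)] In all cases $x\le\max\{625,\ 625A^2,\ 40\sqrt r\,A^3\}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{genus}
Let $\TT$ be a variation of K3 type with $T^\Gamma=0$. Then $h(\TT)\le B(r,g)^r$, where
$$B(r,g)=\begin{cases}625&\text{for } g\le1,\\ 10^4\sqrt r\,g^3&\text{for } g\ge2.\end{cases}$$
\end{thm}

Until the proof of Theorem \ref{genus} we assume that $\TT$ is transcendental. We first fix some notation. Let $P\subset V$ be the positive plane spanned by the real and imaginary parts of $\omega$. For $v\in V$ put
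$$R(v)=\frac{2|(v,\omega)|^2}{(\omega,\bar\omega)},\qquad |v|^2=2R(v)-(v,v).$$
Then $R(v)$ is the square of the projection of $v$ to $P$, and $|v|$ is the Hodge norm. A vector $v\ne0$ is a \emph{Hodge vector} at a point if $R(v)$ vanishes there. Covolumes are taken with respect to the Hodge norm, and the volume form of $V$ does not depend on the point. Dual lattices, orthogonal complements and Fourier transforms are taken with respect to $(\,,)$.

In a local coordinate $z$, let $\omega'$ be the component of $d\omega/dz$ in $P^\perp\otimes\C$. Then
$$\Omega=\tfrac{i}{2\pi}\rho\,dz\wedge d\bar z,\qquad \rho=|\omega'|^2/(\omega,\bar\omega).$$
We use three standard facts, for which we refer to \cite{Schmid}.
\begin{enumerate}
\item[(H1)] Griffiths' curvature formula gives $dd^c\log\rho\ge\Omega$. By the Ahlfors--Schwarz lemma, $2\pi\Omega$ is at most the hyperbolic area form. Hence
\begin{equation}\label{arakelov}
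0<A\le 2g-2+s ,
\end{equation}
and $\rho\le 1/(2y^2)$ after any pullback to the upper half-plane, where $y$ is the imaginary part.
\item[(H2)] A local monodromy has Jordan decomposition $\gamma=\gamma_se^N$ with $\gamma_s$ of finite order. Since $h^{2,0}=1$, the limit mixed Hodge structure shows that $N$ has rank $0$ or $2$.
\item[(H3)] The invariants in $T\otimes\Q$ of a subgroup of finite index of $\Gamma$ form a constant sub-Hodge structure. Such a substructure either contains $\omega$ after complexification or is orthogonal to $\omega$. So every nonzero vector of $T$ has an infinite orbit.
\end{enumerate}
Finally, for a Euclidean lattice $\Lambda$ of rank $b\ge0$ and for $t>0$, Poisson's formula gives
\begin{equation}\label{theta}
\sum_{v\in\Lambda\setminus0}e^{-\pi t|v|^2}\ge\frac{t^{-b/2}}{\covol\Lambda}-1 .
\end{equation}

\subsection{The Green function}
By a \emph{weight} we mean a bounded $\Gamma$-invariant function $w:V\to[0,\infty)$, supported on finitely many lattices $\alpha T$ with $\alpha>0$ real, such that
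$$\sum_v w(v)f(v)=\sum_v w(v)\hat f(v)$$
for all even Schwartz functions $f$. For instance, if $\Lambda\subset\alpha T$ is an invariant lattice of rank $r$, then
$$w_\Lambda=\mathbf 1_\Lambda+(\covol\Lambda)^{-1}\mathbf 1_{\Lambda^\vee}$$
is a weight. To a weight $w$ we attach
$$G=\sum_{v\neq0}w(v)\xi(v),\qquad\text{where}\quad \xi(v)=e^{\pi(v,v)}\int_1^\infty e^{-2\pi tR(v)}\frac{dt}t,$$
and the positive measure
$$Z_w=\sum_{v\ne0}w(v)e^{-\pi|v|^2}\operatorname{div}(v,\omega).$$
Both descend to $U$. For $p\in S$ with a local coordinate $z$ we put
$$\nu_p=\liminf_{z\to0}\frac{G}{\log|z|^{-2}}\ge0 .$$

\begin{prop}\label{green}
For every weight $w$ we have
$$Z_w(U)+\sum_{p\in S}\nu_p\le w(0)A .$$
If $S$ is empty, equality holds.
\end{prop}

\begin{proof}
We first show that the series $G$ converges in $L^1_{\rm loc}$. We have
\begin{equation}\label{xi}
\xi(v)=e^{-\pi|v|^2}\int_1^\infty e^{-2\pi(t-1)R(v)}\frac{dt}t\le e^{-\pi|v|^2}\log\Big(1+\frac1{2\pi R(v)}\Big).
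\end{equation}
It is thus enough to bound the integral of $\log^+(1/R(v))$ over a compact set by a polynomial in the size of $v\in T\setminus0$.

Let $V_0\subset V$ be the space of real vectors identically orthogonal to $\omega$. It is invariant and negative definite. Write $v=v_0+v_1$ with $v_0\in V_0$ and $v_1\in V_0^\perp$. Let $\|\cdot\|$ be the Hodge norm at a base point. Let $K\geq2$ bound the norms of a finite symmetric set of generators of $\Gamma$. Suppose that $K^\ell\|v_1\|\le1$. Since $\Gamma$ acts isometrically on $V_0$, all words of length at most $\ell$ send $v$ into the ball of radius $\|v\|+1$. By (H3) these words give at least $\ell+1$ different points of $T$. Hence $\ell=O(\|v\|^r)$, that is $\log^+(1/\|v_1\|)=O(\|v\|^r)$. Moreover $R(v)=\|v_1\|^2R(v_1/\|v_1\|)$. The functions $(a,\omega)$, for unit vectors $a\in V_0^\perp$, form a compact family of nonzero holomorphic functions, so the logarithms of their moduli are bounded in $L^1_{\rm loc}$. This proves the convergence.

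Next, we have $dd^c\log R(v)=\Omega+\operatorname{div}(v,\omega)$ and $\partial_z\log R(v)=(v,\omega')/(v,\omega)$. The first two derivatives of $\int_1^\infty e^{-2\pi tR}dt/t$ with respect to $\log R$ are $-e^{-2\pi R}$ and $2\pi Re^{-2\pi R}$. With $u=\omega'/|\omega'|$ we obtain Kudla's equation
$$dd^c\xi(v)=f(v)\,\Omega-e^{-\pi|v|^2}\operatorname{div}(v,\omega),\qquad f(v)=\big(4\pi|(v,u)|^2-1\big)e^{-\pi|v|^2}.$$
Splitting $u$ into real and imaginary parts, we see that $f$ is a convex combination of functions $(4\pi(v,a)^2-1)e^{-\pi|v|^2}$, where $a\in P^\perp$ is a unit vector. These are Hermite functions of degree two, so $\hat f=-f$. Hence $\sum w(v)f(v)=0$. As $f(0)=-1$, we get
\begin{equation}\label{ddc}
dd^cG=w(0)\Omega-Z_w .
\end{equation}
If $S$ is empty, we integrate this over $C$.

In general, for $p\in S$ let $m_p(\ell)$ be the mean of $G$ on the circle $\log|z|^{-2}=\ell$. It is locally Lipschitz, because $dd^cG$ is a measure. Let $U'$ be the complement of the discs bounded by circles with parameters $\ell_p$. For almost all choices of the $\ell_p$, Stokes' theorem gives
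$$w(0)\int_{U'}\Omega-Z_w(U')=\sum_{p\in S}m_p'(\ell_p).$$
Since $\liminf m_p(\ell)/\ell\ge\nu_p$, we can let each $\ell_p$ tend to infinity in such a way that $\liminf m_p'(\ell_p)\ge\nu_p$. The assertion follows.
\end{proof}

\subsection{The singular fibers}
Let $T_1\subset T\otimes\Q$ be the inverse image of $(T\otimes\Q/\Z)^\Gamma$, so that $[T_1:T]=x^r$. Let $\Lambda_0$ and $\Lambda_1$ be the real multiples of $T$ and $T_1$ of covolume one. Then
\begin{equation}\label{cong}
x\Lambda_0\subset\Lambda_1,\qquad(\delta-1)\Lambda_1\subset x\Lambda_0\quad\text{for all }\delta\in\Gamma .
\end{equation}
The next lemma says that, for large $x$, a small element of $\Gamma$ produces many short vectors.

\begin{lem}\label{short}
Fix a Hodge norm on $V$ and let $\delta\in\Gamma$. Let $M$ be the image of $\delta-1$, let $b=\dim M$, and let $\Pi$ be the product of the nonzero singular values of $\delta-1$. Put
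$$c_0=\covol(\Lambda_0\cap M),\qquad c_1=\covol(\Lambda_1^\vee\cap M).$$
Then $c_0=\covol(\Lambda_0^\vee\cap M^\perp)$, $c_1=\covol(\Lambda_1\cap M^\perp)$, and
$$c_0^{-1}+c_1^{-1}\ge2x^{b/2}\,\Pi^{-1/2}.$$
\end{lem}

\begin{proof}
The form identifies $V/M^\perp$ isometrically with the dual of $M$. For $\Lambda=\Lambda_0$ or $\Lambda_1^\vee$, the image of $\Lambda^\vee$ in $V/M^\perp$ is the dual lattice of $\Lambda\cap M$. As $\Lambda^\vee$ has covolume one, this gives the two equalities.

The kernel of $\delta-1$ is $M^\perp$. Hence $(\delta-1)\Lambda_1$ has covolume $\Pi/c_1$. By \eqref{cong} it is contained in $x(\Lambda_0\cap M)$, so $\Pi/c_1\ge x^bc_0$. We conclude by the inequality between the arithmetic and geometric means.
\end{proof}

We now take the weight $w=w_{\Lambda_0}+w_{\Lambda_1}$, for which $w(0)=4$. All terms of $G$ are positive, so any partial sum gives a lower bound for $\nu_p$.

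\begin{prop}\label{local}
Assume that $x\ge12$. Let $\gamma$ be the local monodromy at $p\in S$. Then
$$\nu_p\ge\begin{cases}\sqrt{x/3}-1&\text{if $\gamma$ has finite order},\\ x/(48\pi)&\text{if $\gamma$ has infinite order}.\end{cases}$$
\end{prop}

\begin{proof}
Suppose that $\gamma$ has finite order $m$. After the base change $z=\zeta^m$ the variation extends to $\zeta=0$, and $\omega(0)$ is an eigenvector of $\gamma$. In particular $\gamma$ preserves the Hodge norm at $\zeta=0$. We apply Lemma \ref{short} to this norm and to $\delta=\gamma$. Then $b\ge1$ and $\Pi\le2^b$.

If the eigenvalue of $\omega(0)$ is $1$, then $M$ is orthogonal to $\omega(0)$. Otherwise $M^\perp$ is orthogonal to $\omega(0)$. For a Hodge vector $v$ at $\zeta=0$ we have $R(v)=O(|\zeta|^2)$, so
$$\xi(v)\ge\tfrac1m e^{-\pi|v|^2}\log|z|^{-2}-O(1),$$
where the norm is taken at $\zeta=0$. We sum over the two lattices of Lemma \ref{short} in $M$, respectively in $M^\perp$. By \eqref{theta},
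$$\nu_p\ge\frac{c_0^{-1}+c_1^{-1}-2}m\ge\frac{2(x/2)^{b/2}-2}m .$$
The characteristic polynomial of $\gamma$ on $M$ is a product of cyclotomic polynomials $\Phi_d$. Since $d\le6^{\varphi(d)/2}$ for all $d$, we have $m\le6^{b/2}$. Thus
$$\nu_p\ge2(x/12)^{b/2}-2\cdot6^{-b/2}\ge\sqrt{x/3}-1 .$$

Suppose now that $\gamma=\gamma_se^N$ with $N\ne0$. Write $z=e^{2\pi i\tau}$ and $y=\operatorname{Im}\tau$. All norms are taken at $\tau$, and all error terms are uniform as $y\to\infty$.

We first estimate $N$. At a given point let us normalize $(\omega,\bar\omega)=1$. For a flat vector $v$ with component $v'$ in $P^\perp$, we have $|v|^2=2|(v,\omega)|^2+|v'|^2$. By (H1),
$$\big|\partial_\tau|v|^2\big|=4|(v,\omega)|\,|(v,\omega')|\le\sqrt{2\rho}\,|v|^2\le|v|^2/y .$$
So the gradient of $\log|v|$ has length at most $1/y$, and $\|\gamma^k\|\le e^{|k|/y}$ for all $k$. Choose $n\geq1$ such that $\gamma^n=e^{nN}$. The singular values of an element of $O(2,r-2)$ have the form $\sigma_1^{\pm1},\sigma_2^{\pm1},1,\dots,1$, with only one pair if $r=3$. As $\gamma^n$ has trace $r$, the Hilbert--Schmidt norm satisfies
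$$\|\gamma^n-1\|_{\rm HS}^2=\|\gamma^n\|_{\rm HS}^2-r\le8\sinh^2(n/y).$$
Taking the logarithm of $\gamma^n$, we find $\|N\|^2_{\rm HS}\le(8+o(1))/y^2$.

By (H2) the image of $N$ is a rational plane. So $\gamma_s$ acts on it with some order $m\le6$. We apply Lemma \ref{short} to $\delta=\gamma^m$. The operator $N$ has its image in the kernel of $\gamma_s^m-1$, and therefore kills the image of $\gamma_s^m-1$. Hence
$$\delta-1=(\gamma_s^m-1)+(e^{mN}-1),$$
where the summands have ranks $b-2$ and $2$. All singular values of $\delta-1$ are at most $2+o(1)$. By Weyl's inequality, the two smallest nonzero ones are bounded by those of $e^{mN}-1$. The product of the latter is at most $\frac12\|e^{mN}-1\|_{\rm HS}^2\le(4m^2+o(1))/y^2$. Thus $\Pi\le(36\cdot2^b+o(1))/y^2$, and
$$c_0^{-1}+c_1^{-1}\ge\big(\tfrac13-o(1)\big)(x/2)^{b/2}\,y .$$

Since $R(v)\le|v|^2$, the equality in \eqref{xi} gives $\xi(v)\ge\int_1^\infty e^{-\pi(2t-1)|v|^2}dt/t$. By \eqref{theta}, for every fixed $Y>1$,
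$$G\ge\int_1^Y\Big((2t-1)^{-b/2}(c_0^{-1}+c_1^{-1})-2\Big)\frac{dt}t .$$
We have $\int_1^\infty(2t-1)^{-b/2}dt/t\ge1/b$ and $\log|z|^{-2}=4\pi y$. Letting first $y$ and then $Y$ tend to infinity, we get
$$\nu_p\ge\frac{(x/2)^{b/2}}{12\pi b}\ge\frac x{48\pi},$$
because $b\ge2$ and $x\ge12$.
\end{proof}

\subsection{Variations without singular fibers}
When $S$ is empty, we replace the singular fiber by a point carrying a short Hodge vector.

\begin{prop}\label{compact}
If $S$ is empty, then $x\le40\sqrt r\,A^3$.
\end{prop}

\begin{proof}
Here $A$ is the degree of a line bundle, hence a positive integer. Let $v$ be a Hodge vector in $\Lambda_i$ or $\Lambda_i^\vee$ at some point. By \eqref{theta} its multiples contribute at least $|v|^{-1}-1$ to $Z_{w_{\Lambda_i}}(C)=2A$. So
\begin{equation}\label{gap}
|v|\ge1/(3A).
\end{equation}

\textbf{Claim.} At some point $\Lambda_1$ contains a Hodge vector $v$ with $|v|\le2\sqrt r\,A$.

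For an invariant lattice $\Lambda$ put
$$E_\Lambda(\lambda)=\sum_{p\in C}\ \sum_{v\in\Lambda\setminus0}\operatorname{ord}_p(v,\omega)\,e^{-\pi\lambda|v|^2}.$$
Proposition \ref{green}, applied to the weight of the lattice $\sqrt\lambda\Lambda_1$, reads
$$E_{\Lambda_1}(\lambda)+\lambda^{-r/2}E_{\Lambda_1^\vee}(1/\lambda)=(1+\lambda^{-r/2})A .$$
Take $\lambda=1/(10A^2)$. By \eqref{gap} we have $E_{\Lambda_1^\vee}(1/\lambda)\le e^{-\pi}E_{\Lambda_1^\vee}(1)<A/10$. Therefore $E_{\Lambda_1}(\lambda)>0.9\,\lambda^{-r/2}A$. If the claim were false, we would have
$$E_{\Lambda_1}(\lambda)\le e^{-\pi r/5}E_{\Lambda_1}(\lambda/2)\le2\big(\sqrt2\,e^{-\pi/5}\big)^r\lambda^{-r/2}A<0.9\,\lambda^{-r/2}A,$$
since $r\ge3$. This contradiction proves the claim.

Fix such a vector $v$ and let $K=4A$. If $kv\in x\Lambda_0$ for some $0<k<K$, then \eqref{gap} applied to $kv/x$ gives $x\le3AK|v|\le24\sqrt r\,A^3$.

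Otherwise put $\beta=K^{1/r}/x$ and $\Lambda=\beta x\Lambda_0$. This lattice has covolume $K$, and by \eqref{cong} the coset $\beta v+\Lambda$ is invariant. Define
$$\mu=\sum_{|k|<K}\Big(1-\frac{|k|}K\Big)\mathbf 1_{k\beta v+\Lambda},\qquad
\mu^*(a)=\frac{\mathbf 1_{\Lambda^\vee}(a)}K\sum_{|k|<K}\Big(1-\frac{|k|}K\Big)e^{2\pi ik(\beta v,a)} .$$
Fej\'er's kernel is nonnegative, so $\mu^*\ge0$. By Poisson's formula $\mu+\mu^*$ is a weight, and its value at $0$ is $2$. If $K\beta|v|\le1/3$, then the vectors $k\beta v$ with $0<|k|<K$ give
$$Z_{\mu+\mu^*}(C)\ge(K-1)e^{-\pi/9}>2A,$$
which contradicts Proposition \ref{green}. Hence $x<3K^{1+1/r}|v|\le40\sqrt r\,A^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
For $x\ge625$ both bounds of Proposition \ref{local} exceed $\frac4{25}\sqrt x$. Proposition \ref{green} then gives $\frac4{25}s\sqrt x\le4A$, which is (a). Part (b) follows from (a) if $s\ge1$, and from Proposition \ref{compact} if $s=0$.
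\end{proof}

To pass to arbitrary variations we need one more lemma.

\begin{lem}\label{finite}
Let a finite group $\Gamma$ act on a lattice $T$ of rank $r$ with $T^\Gamma=0$. Then $\#(T\otimes\Q/\Z)^\Gamma\le2^r$.
\end{lem}

\begin{proof}
Define $T_1$ as before. Let $W$ be the open Voronoi cell of $T$ for an invariant Euclidean norm. If $v\in T_1\cap W$, then each $\gamma v$ lies in $W$ and is congruent to $v$ modulo $T$. Hence $v$ is invariant, so $v=0$. Minkowski's theorem gives $\covol T=\operatorname{vol}W\le2^r\covol T_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genus}]
Suppose first that $\TT$ is transcendental. If $g\le1$, then $0<A\le s$ by \eqref{arakelov}, so Theorem \ref{height}(a) forces $x\le625$. If $g\ge2$ and $x\ge2500$, then $s\le A/2$, so $A\le4g-4$ by \eqref{arakelov}. Theorem \ref{height}(b) now gives $x\le B(r,g)$.

In general, let $\TT'\subset\TT$ be the orthogonal complement of the sublattice of vectors identically orthogonal to $\omega$. Neither $\TT'$ nor $\TT/\TT'$ has invariants, and
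\begin{equation}\label{split}
h(\TT)\le h(\TT')\,h(\TT/\TT').
\end{equation}
The system $\TT/\TT'$ carries a definite flat form, so its monodromy is finite. The variation $\TT'$ is either transcendental or has constant $\C\omega$. In the second case its Hodge norm is flat, so its monodromy is finite too. We conclude by the first paragraph and Lemma \ref{finite}.
\end{proof}

\section{Fibrations by K3 and abelian surfaces}

Let $\pi:X\to Y$ be a surjective morphism of smooth projective varieties whose general fiber $F$ is a K3 or an abelian surface. We assume that
\begin{equation}\label{hyp}
\text{every holomorphic $2$-form on $X$ restricts to zero on $F$.}
\end{equation}
This is clear if $H^2(X,\OO_X)=0$. It also holds if the periods of the fibers vary. Let $I\subset H^2(F,\Z)$ be the lattice of monodromy invariant classes. By the global invariant cycle theorem, $I\otimes\Q$ is the image of $H^2(X,\Q)$. So $I$ consists of divisor classes and contains an ample one. If the very general fiber has Picard number one and degree $2d$, then $|\disc I|=2d$.

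\begin{thm}\label{lattice}
Assume \eqref{hyp}. Put $n=21$ for K3 fibers and $n=5$ for abelian fibers.
\begin{enumerate}
\item[(a)] If $Y$ is a curve of genus $g$, then $|\disc I|\le B(n,g)^n$.
\item[(b)] If $Y$ is rationally connected, of any dimension, then $|\disc I|\le625^n$.
\end{enumerate}
The same bounds hold for the order of the Galois invariant subgroup of the Brauer group of the geometric generic fiber.
\end{thm}

\begin{proof}
The lattices $T=I^\perp$ form a variation of K3 type of rank at most $n$ without invariants. Since $H^2(F,\Z)$ is unimodular, $T^\vee/T$ is equivariantly isomorphic to $I^\vee/I$. The monodromy therefore acts trivially on $T^\vee/T$, and $|\disc I|\le h(\TT)$. The Brauer group of a very general fiber is $T'^\vee\otimes\Q/\Z$, where $T'\subset T$ is its transcendental lattice. So its invariant subgroup has order $h(\TT'^\vee)$. In case (a) we apply Theorem \ref{genus}.

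In case (b), inequality \eqref{split} and Lemma \ref{finite} reduce us to a transcendental variation on an open subset of $Y$. Choose a rational curve through two very general points of $Y$. The restriction of the variation to this curve is still transcendental, and restriction can only increase $h$. So Theorem \ref{genus} applies with $g=0$.
\end{proof}

\begin{rem}
Products $F\times Y$ show that \eqref{hyp} is needed. The bound in (a) must grow at least linearly with $g$. Indeed, for a prime $p$, the fiber product of two $p$-isogenous elliptic surfaces over $X_0(p)$ has $|\disc I|=2p$.
\end{rem}

\subsection{Fiber products}
Schoen's construction can be varied by dividing a fiber product by the graph of an isomorphism between torsion subgroups, and the quotients again have Kummer fibrations. The next corollary limits this variation. It gives an explicit constant, valid also for composite levels, in the genus version of the theorem of \cite{BT}.

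\begin{cor}\label{congruent}
Let $E_1$, $E_2$ be elliptic curves over $\C(C)$ which are not isogenous over this field and not both isotrivial. If the Galois modules $E_1[k]$ and $E_2[k]$ are isomorphic, then $k\le B(4,g)^2$.
\end{cor}

\begin{proof}
The even unimodular lattices $T=\operatorname{Hom}(H_1(E_1,\Z),H_1(E_2,\Z))$ form a variation of K3 type with nonconstant periods. By the theorem of the fixed part, a nonzero invariant vector would be a Hodge vector everywhere, hence an isogeny. So $T^\Gamma=0$.

Lift the given isomorphism to $\phi\in T$. Let $T_0$ be the lattice of those $v\in T$ for which $k$ divides $(v,\phi)$. It is invariant of index $k$, and $T_0^\vee=T+\Z\phi/k$. Let $\gamma\in\Gamma$. Clearly $(\gamma-1)T\subset T_0$. Write $\gamma\phi=\phi+kv$. Comparing squares gives $(v,\phi)=-k(v,v)/2$, so $v\in T_0$. Thus $\Gamma$ acts trivially on $T_0^\vee/T_0$, and $k^2\le h(\TT_0)\le B(4,g)^4$.
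\end{proof}

\subsection{Calabi--Yau threefolds}
By a Calabi--Yau threefold we mean a smooth projective threefold $X$ with $K_X\sim0$ and $H^1(X,\OO_X)=H^2(X,\OO_X)=0$. The base of a K3 fibration on $X$ is then $\PP^1$, and \eqref{hyp} holds.

\begin{thm}\label{cy}
Every Calabi--Yau threefold with a K3 fibration is birational to a hypersurface in $\PP^4$ of degree less than $10^{134}$.
\end{thm}

We first turn the bound for the discriminant into a bound for a polarization. We use the classical theorems of Hermite and Meyer on quadratic forms \cite{Cassels} and standard facts on K3 surfaces \cite{Huy}.

\begin{lem}\label{ample}
Let $X\to\PP^1$ be a K3 fibration satisfying \eqref{hyp}, and put $\Delta=|\disc I|$. There is a line bundle $L$ on $X$ which is very ample on the general fiber $F$ and satisfies $L^2F\le54\cdot10^6\Delta$.
\end{lem}

\begin{proof}
We first find $v\in I$ with $0<v^2\le6\Delta$. Suppose that $I$ contains a primitive isotropic vector $a$. Write $a\cdot I=k\Z$ with $k>0$. The class of $a/k$ in $I^\vee/I$ has order $k$, so $k\le\Delta$. Choose $a'\in I$ with $a\cdot a'=k$. Then $(a'+ja)^2$ lies in $(0,2k]$ for a suitable integer $j$.

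Otherwise $I$ has rank at most $4$, by Meyer's theorem. By Hermite's inequality, a lattice of rank $l\le4$ and determinant $D$, definite or not, has a primitive vector whose square is at most $2|D|^{1/l}$ in absolute value. We choose such a vector, project to its orthogonal complement, and repeat. The determinant of each projected lattice is $\pm\Delta$ divided by a nonzero integer. So we get a basis $b_i$ of $I$ whose Gram--Schmidt vectors satisfy $|(b_i^*)^2|\le2\Delta$. Let $j$ be the first index with $(b_j^*)^2>0$. Let $k\ge1$ be minimal with $(kb_j^*)^2>3\Delta/2$; then $(kb_j^*)^2\le6\Delta$. The lattice $I$ contains a vector $v=kb_j^*+\sum_{i<j}t_ib_i^*$ with all $|t_i|\le1/2$, and it satisfies $0<v^2\le6\Delta$.

Now work on the geometric generic fiber. Changing the sign, we may assume that $v$ is in the positive cone. Its orbit under the Weyl group contains exactly one nef class $L_0$, which is therefore Galois invariant. Let $Z$ be the sum of the effective $(-2)$-classes orthogonal to $L_0$. These are the positive roots of an ADE system of rank at most $19$, so there are at most $342$ of them. Put $H=1000L_0-Z$. Then $0<H^2\le10^6v^2$ and $HL_0>0$.

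Let $E$ be a $(-2)$-curve and $a=L_0E$. If $a=0$, then $HE=2$. If $a\ge1$, the projection of $E$ to the definite space $L_0^\perp$ has square $-2-a^2/L_0^2\ge-\frac52a^2$. Hence $|ZE|\le342\sqrt5\,a<1000a$, and again $HE>0$. So $H$ is ample and $3H$ is very ample. By Tsen's theorem the invariant class $3H$ comes from a line bundle on the generic fiber, and we extend it to $X$.
\end{proof}

The passage from the fiber to the threefold is a standard use of Nadel vanishing \cite[Chapter 9]{Laz}.

\begin{proof}[Proof of Theorem \ref{cy}]
Let $L$ be as in Lemma \ref{ample} and put $e=L^2F$. By Theorem \ref{lattice},
$$e\le54\cdot10^6\cdot5^{84}<3\cdot10^{66}.$$
Adding a multiple of $F$ to $L$, we may assume that $\pi_*L=\bigoplus\OO(a_i)$ with $\min a_i=0$. Then $|L|$ cuts out the complete linear system on a general fiber, and $|L+F|$ defines a birational map. In particular $L+F\sim_\Q H+E$, where $H$ is an ample and $E$ an effective $\Q$-divisor.

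We claim that for rational $t>2e$ there is no effective $\Q$-divisor $D\sim_\Q L-tF$. Suppose there is one. Choose positive rational numbers $\epsilon,\delta$ and a positive integer $m$ such that
$$\epsilon t>2+\delta,\qquad(\epsilon+\delta)e+1/m<1 .$$
For a general $M\in|mL|$ put
$$\Theta=\epsilon D+\delta E+\frac{1-\epsilon-\delta}mM .$$
On a general fiber $M$ is smooth, while $D$ and $E$ have multiplicity at most $e$ at every point, because $L|_F$ is very ample. So $\Theta$ has multiplicity less than $1$ along this fiber, and the multiplier ideal $\mathcal J(\Theta)$ is trivial there. The class
$$L-2F-\Theta\sim_\Q\delta H+(\epsilon t-2-\delta)F$$
is ample and $K_X\sim0$. Hence $H^1(X,\OO(L-2F)\otimes\mathcal J(\Theta))=0$ by Nadel's theorem. The sheaf $\pi_*(L\otimes\mathcal J(\Theta))$ has finite colength in $\pi_*L$, so the Leray spectral sequence gives $H^1(\PP^1,(\pi_*L)(-2))=0$. This contradicts $\min a_i=0$.

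It follows that $m(L+F)-jF$ has no sections for $j>(2e+1)m$. Restricting repeatedly to $F$, we get
$$h^0(X,m(L+F))\le\big((2e+1)m+1\big)\big(em^2/2+2\big).$$
So the image of $X$ under $|L+F|$ has degree at most $3e(2e+1)<10^{134}$. A general projection maps it birationally onto a hypersurface in $\PP^4$.
\end{proof}

\begin{rem}
For abelian fibrations Theorem \ref{lattice} bounds the invariant lattice, but we do not prove the analogue of Theorem \ref{cy}. The generic fiber is a torsor, on which an invariant class need not come from a line bundle. Also, unlike the bounds of \cite{BT, LY}, ours depend on the genus of the base and not only on its gonality.
\end{rem}

\begin{ex}
For non-isotrivial fibrations over $\PP^1$ the results read as follows.
\[
\begin{tabular}{l|c|c}
very general fiber & $r$ & bound\\
\hline
K3 surface of degree $2d$, Picard number one & $21$ & $2d\le5^{84}$\\
abelian surface of type $(1,d)$, Picard number one & $5$ & $2d\le5^{20}$\\
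$E_1\times E_2$, non-isogenous, with $E_1[k]\simeq E_2[k]$ over $\C(t)$ & $4$ & $k\le5^{8}$
\end{tabular}
\]
We have not tried to optimize the constants, and we expect them to be far from sharp. For comparison, the abelian fibered Calabi--Yau threefolds of Gross and Popescu \cite{GP} have $d\le10$.
\end{ex}

\end{document}
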